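\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\mathbf X}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\q}{\mathsf q}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Rough paths without Gaussianity]{L\'evy's area governs the full rough path: existence and exact rates without Gaussianity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of Gaussian rough paths rests on three hypotheses: the law is Gaussian, the components are independent, and the covariance has finite $\rho$-variation for some $\rho<2$. We show that the first is not needed. For a process with i.i.d.\ components of arbitrary law, all iterated integrals converge in all moments at a given polynomial rate if and only if $\int X^1\,dX^2$ does. If the paths are H\"older continuous of order above $1/4$, the covariance alone yields the rough path lift and its Wong--Zakai rate, in probability. For Gaussian processes we determine the exact Wong--Zakai exponent, prove that the third hypothesis is necessary for it to be positive, and replace independence by a necessary and sufficient condition on the mean area. The converse statements allow the coordinates to be sampled at different times. All results come from one estimate, valid for every stochastic process and every H\"older exponent, which bounds the whole signature by weighted sums of areas of triangles.
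\end{abstract}

\maketitle

\section{Introduction}

In Lyons' theory \cite{L98,FV10}, the equation
\begin{equation}\label{rde}
dy_t=\sum_{i=1}^dV_i(y_t)\,dx^i_t,\qquad y_0\in\R^e,
\end{equation}
can be solved for a driver $x\colon[0,1]\to\R^d$ of any H\"older regularity, once sufficiently many iterated integrals of $x$ are given. For a random driver $X$ one tries to obtain these integrals as limits along smooth approximations. This raises two basic questions. For which processes do the limits exist, and how fast are they reached?

For Gaussian processes with independent components, the known answers are phrased through the covariance. Write $X_I=X_{s,t}=X_t-X_s$ for $I=[s,t]$, and $R^i(I\times J)=E[X^i_IX^i_J]$. The covariance has \emph{finite $\rho$-variation} if
\[
\sup_{D,D'}\sum_{I\in D,\,J\in D'}|R^i(I\times J)|^\rho<\infty\qquad(i=1,\dots,d),
\]
where $D,D'$ range over the partitions of $[0,1]$ and $I,J$ over their intervals. Coutin and Qian \cite{CQ02} lifted fractional Brownian motion (fBm) with Hurst index $H>1/4$. Friz and Victoir \cite{FV10a} showed that finite $\rho$-variation with $\rho<2$ suffices in general. Friz and Riedel \cite{FR14} then proved, in the H\"older-controlled case, that Wong--Zakai approximations of mesh $1/k$ converge at the a.s.\ rate $k^{-(1/\rho-1/2-\varepsilon)}$, which settled a conjecture of \cite{DNT12}. Later work gave a shorter proof \cite{RX13}, rates in $L^r$ \cite{BFRS16}, and many examples \cite{FGGR16}. Gassiat and Klose \cite{GK} found another sufficient condition, stated in terms of the Cameron--Martin space.

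The $L^2$ estimate on the second level uses only independence and second moments (see \cite[Chapter 10]{FH20}). The higher levels have been treated with Wick's formula, hypercontractivity or the Poincar\'e inequality. They are needed for existence when $\rho\ge3/2$, and they enter the proof of the sharp rate for every $\rho$. We show that the passage from the second level to all others has nothing to do with Gaussian measures, and that it costs nothing in the rate.

All processes on $[0,1]$ are continuous, and $X_0=0$. We write $S(x)$ for the signature of a path $x$ of bounded variation, $\pi_n$ for the projection to level $n$, and $x^D$ for the polygon that interpolates $x$ on $D$. A natural lift should not depend on how the driver is approximated, so we admit a wide class of approximations.

\begin{definition}
Let $\cC_L(X)$ be the set of processes $Z$ of the form
\[
Z^i_t=\int X^i_{\tau(t)}\,\nu^i(d\tau),\qquad i=1,\dots,d,
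\]
where each $\nu^i$ is a deterministic probability measure on the nondecreasing $L$-Lipschitz maps $\tau\colon[0,1]\to[0,1]$. For $0<h\le1$, an \emph{$h$-approximation} of $X$ is a polygon $Y=Z^D$ with mesh $|D|\le h$, where $Z\in\cC_2(X)$ is built from maps $\tau$ that fix $0$ and $1$ and move no point by more than $h$.
\end{definition}

The choice $\tau(t)=t$ gives the usual polygons $X^D$. Averaging $\tau(t)=t+v\min(h,t,1-t)$ over $v\in[-1,1]$ gives mollifications, interpolated on an arbitrarily fine grid. Each coordinate may also be read at its own times, as in the lead--lag paths of \cite{FHL16}.

We say that random variables indexed by the $h$-approximations are $O(h^\kappa)$ \emph{in all moments} if, after division by $h^\kappa$, they are bounded in every $L^r$, $r<\infty$. They are $O(h^\kappa)$ \emph{in probability} if, after this division, they are tight. The inhomogeneous $\gamma$-H\"older distance on the first $N$ levels is denoted by $\dist_{\gamma,N}$.

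\begin{definition}
Let $X$ have $\alpha$-H\"older paths, $0<\alpha\le1$, and let $\theta>0$. We say that $X$ \emph{lifts at rate $\theta$} if there is a random geometric H\"older rough path $\bX$ above $X$ such that the $h$-approximations $Y$ satisfy
\begin{equation}\label{rate1}
\big|\pi_n\big(S(Y)_{0,1}-\bX_{0,1}\big)\big|=O(h^\theta)\qquad\text{for every }n,
\end{equation}
and such that for each $\eta<\min(\alpha,\theta)$ there is $\gamma>0$ with
\begin{equation}\label{rate2}
\dist_{\gamma,N}\big(S(Y),\bX\big)=O(h^\eta)\qquad\text{for every }N.
\end{equation}
We add the words \emph{along polygons} if this is asserted only for $Y=X^D$, $h=|D|$.
\end{definition}

Our first main result has a single hypothesis: the covariation of each component with an independent copy of itself vanishes at a polynomial rate.

\begin{theorem}\label{thm1}
Let $X$ have independent components, of arbitrary law, with finite moments of all orders. Let $\tilde X$ be an independent copy of $X$ and let $\theta>0$. Suppose that
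\begin{equation}\label{cross}
\Big\|\sum_{I\in D}X^i_I\tilde X^i_I\Big\|_{L^r}\le C_r|D|^\theta\qquad\text{for all $i$, all $r<\infty$ and all partitions $D$.}
\end{equation}
Then the $\alpha$-H\"older seminorm of $X$ has all moments whenever $\alpha<\theta/2$. For any $\alpha\in(0,1]$ for which it has all moments, $X$ lifts at rate $\theta$ in all moments.

Conversely, let $d\ge2$ and let the components be identically distributed. If $\int_0^1Y^1\,dY^2$ converges with error $O(h^\theta)$ in all moments, then \eqref{cross} holds.
\end{theorem}

For $r=2$, condition \eqref{cross} involves only second moments. It reads
\begin{equation}\label{cov}
\sum_{I,J\in D}R^i(I\times J)^2\le C|D|^{2\theta}\qquad\text{for all $i$ and all partitions $D$.}
\end{equation}
This is the Friz--Victoir condition in another form. It holds for some $\theta>0$ exactly when $X$ is H\"older continuous in $L^2$ and has finite $\rho$-variation for some $\rho<2$ (Proposition \ref{rho}). In the setting of \cite{FR14} it holds with $\theta=1/\rho-1/2$. Under a mild assumption on the paths, it is all that is needed.

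\begin{theorem}\label{thm2}
Let $X$ have independent, square integrable components, of arbitrary law, which satisfy \eqref{cov}. Suppose that the paths are a.s.\ $\alpha$-H\"older and of finite $p$-variation for some $p<4$; the latter is automatic if $\alpha>1/4$. Then $X$ lifts at rate $\theta$ in probability.
\end{theorem}

Let the vector fields in \eqref{rde} be smooth and bounded, with bounded derivatives of all orders. Write $y(Y)$ and $y(\bX)$ for the solutions driven by $Y$ and by $\bX$.

\begin{corollary}\label{corWZ}
Let $\eta<\min(\alpha,\theta)$. Under the hypotheses of either theorem, $|y(Y)-y(\bX)|_\infty=O(h^\eta)$ in probability. Under those of Theorem \ref{thm1}, any sequence $Y_k$ of $1/k$-approximations satisfies $|y(Y_k)-y(\bX)|_\infty=O(k^{-\eta})$ outside a null set that does not depend on the equation.
\end{corollary}

For Gaussian processes we obtain the exact exponent of each individual process. Let $\eta_*$ be the supremum of those $\eta$ for which, for every equation as above, $y(Y)$ converges uniformly with error $O(h^\eta)$ in probability. Let $\theta_*$ be the supremum of the exponents $\theta>0$ in \eqref{cov}, and $\alpha_*\le1$ that of the H\"older exponents of the paths, with $\sup\emptyset=0$.

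\begin{corollary}\label{corG}
Let $X\not\equiv0$ be a centred Gaussian process with $d\ge2$ i.i.d.\ components. Then
\[
\eta_*=\min(\alpha_*,\theta_*).
\]
In particular, $\eta_*>0$ if and only if $X$ is H\"older continuous and its covariance has finite $\rho$-variation for some $\rho<2$.
\end{corollary}

Independence of the components can also be removed.

\begin{theorem}\label{thm3}
Let each component of $X$ satisfy \eqref{cross}, with arbitrary dependence between the components, and let $\alpha$ be as in Theorem \ref{thm1}.
\begin{enumerate}
\item Let $X$ be centred and Gaussian, and put $m(D)=\sum_{[s,t]\in D}E[X_s\otimes X_t-X_t\otimes X_s]$. Then $X$ lifts along polygons at rate $\theta$ in all moments if and only if
\begin{equation}\label{mean}
|m(D)-m(D')|\le C|D|^\theta\qquad\text{whenever }D\subset D'.
\end{equation}
\item Let $X_t=\sum_kf_k(t)\chi_k$, with deterministic real functions $f_k$ and independent centred random vectors $\chi_k\in\R^d$, the series converging in every $L^r$. Then $X$ lifts along polygons at rate $\theta$ in all moments.
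\end{enumerate}
\end{theorem}

Our last theorem assumes no structure at all. Say that a functional $\Phi$ of polygons \emph{converges robustly at rate $\theta$} if for all $L$, $r$ and $\eta<\theta$ there is $C$ such that
\[
\|\Phi(Z^D)-\Phi(Z^{D'})\|_{L^r}\le C|D|^\eta\qquad\text{for all }Z\in\cC_L(X)\text{ and }D\subset D'.
\]

\begin{theorem}\label{thm4}
Let $X$ be any process whose $\alpha$-H\"older seminorm has all moments, for some $\alpha>0$, and let $\theta>0$. Then all iterated integrals converge robustly at rate $\theta$ if and only if all line integrals $\int_0^1P(z)\,dz^j$ with polynomial $P$ do. In that case $X$ lifts along polygons, in all moments, at every rate below $\theta$.
\end{theorem}

We add some comments on scope and method.

\begin{itemize}
\item The threshold $H=1/4$ of \cite{CQ02} and the rate $2H-1/2$ of \cite{FR14} belong to the covariance of fBm and not to its law. They hold for all self-similar processes with stationary increments, independent components and all moments (Example \ref{exH}). For fBm itself, a much stronger non-existence result for $H\le1/4$ is proved in \cite{CF26}.

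\item The criterion of \cite{GK} requires a H\"older exponent above $1/4$, or above $1/6$ for i.i.d.\ components. Theorem \ref{thm1} removes this restriction (Example \ref{exGK}).

\item The estimates are uniform over classes of laws. Under the hypotheses of Theorem \ref{thm2}, a functional limit theorem therefore upgrades itself to the rough path topology (Corollary \ref{corIP}).

\item The converse statements use approximations that read the coordinates at different times. Some such freedom is necessary. If $X_t=g(t)\chi$ with a random vector $\chi$, then $S(X^D)_{0,1}$ does not depend on $D$, however rough $g$ is. We do not treat rates slower than polynomial, and we claim no moment bounds for the error of $y$.

\item The central result is Theorem \ref{main}. It rests on the following observation. An error bound that holds for \emph{all} partitions survives changes of sign, and so it bounds a square function, as in Orlicz's theorem on unconditional series. The part of the signature that is not explained by increments is then square summable. Its interaction with the area is handled by the Cauchy--Schwarz inequality, path by path. Unlike the stochastic sewing lemma \cite{Le20}, this uses no filtration. The idea of lowering the H\"older exponent, at the price of more levels, in order to reach the sharp rate for \eqref{rde} is taken from \cite{FR14}. The decoupling identities used for Theorem \ref{thm3} are classical \cite{DG99}.
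\end{itemize}

Section \ref{s2} fixes notation. Section \ref{s3} contains two deterministic lemmas on polygons, and Section \ref{s4} the inequalities that replace Wick's formula. Section \ref{s5} derives all levels from the second. The results above are proved in Section \ref{s6}, which ends with an invariance principle and the simplified Euler scheme.

\section{Notations and basic definitions}\label{s2}

Tensor powers of $\R^d$ carry their Euclidean norms. Products of tensor series are tensor products, and $[a,b]=ab-ba$. The signature of a path of bounded variation is the series with
\[
\pi_nS(x)_{s,t}=\int_{s<u_1<\dots<u_n<t}dx_{u_1}\otimes\dots\otimes dx_{u_n},\qquad \pi_0S(x)_{s,t}=1 .
\]
It satisfies Chen's identity $S(x)_{s,t}=S(x)_{s,u}S(x)_{u,t}$, and a segment with increment $a$ has signature $e^a$. On series with $\pi_0g=1$ put
\[
\|g\|_{(N)}=\max_{1\le n\le N}\big(n!\,|\pi_ng|\big)^{1/n}.
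\]
By the binomial formula, $\|gg'\|_{(N)}\le\|g\|_{(N)}+\|g'\|_{(N)}$. For two-parameter functions $\mathbf x,\mathbf y$ satisfying Chen's identity, let
\[
\|\mathbf x\|_{\gamma,N}=\sup_{s<t}\frac{\|\mathbf x_{s,t}\|_{(N)}}{(t-s)^\gamma},\qquad
\dist_{\gamma,N}(\mathbf x,\mathbf y)=\max_{n\le N}\,\sup_{s<t}\frac{|\pi_n(\mathbf x_{s,t}-\mathbf y_{s,t})|}{(t-s)^{n\gamma}} .
\]
A geometric $\gamma$-H\"older rough path is a limit of signatures of Lipschitz paths in $\dist_{\gamma,\lfloor1/\gamma\rfloor}$. We identify it with its extension to all levels. We need one result of rough path theory, the continuity theorem of Lyons \cite{L98}, in the form of \cite[Theorem 10.26]{FV10}.

\begin{quote}
\textbf{(L)} Let $N=\lfloor1/\gamma\rfloor$. The solution of \eqref{rde} extends to geometric $\gamma$-H\"older rough paths $\mathbf x$. On every set where $\|\mathbf x\|_{\gamma,N}$ is bounded, it is a Lipschitz function of $(y_0,\mathbf x)$, for the distance $\dist_{\gamma,N}$ on drivers and the uniform norm on solutions.
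\end{quote}

We shall also meet processes indexed by a finite set. So $T$ denotes either $[0,1]$ or a finite subset of it containing $0$ and $1$, and $|X|_{C^\alpha}$ is the H\"older seminorm on $T$.

A \emph{family} $\cI$ is a finite collection of intervals with disjoint interiors, ordered from left to right. Unless we say otherwise, their endpoints lie in $T$. We write $|\cI|$ for the greatest length of a member, and $x_\cI=(x_I)_{I\in\cI}$. The family is \emph{split} if each member $I$ has been cut, at an interior point of $T$, into a left part $I^-$ and a right part $I^+$. We then set
\[
A_I=[X_{I^-},X_{I^+}] .
\]
The entries of $A_I$ are twice the signed areas of the coordinate projections of a triangle.

For a finite set $P\subset T$, the \emph{intervals of $P$} are those between consecutive points. We write $S^P=S(X^P)$. If $K$ has endpoints in $P$, we put
\[
F^P_K=S^P_K-e^{X_K}.
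\]
The levels $0$ and $1$ of $F^P_K$ vanish.

Finally, $\|\xi\|_{L^p}=(E|\xi|^p)^{1/p}$ for every $p>0$. H\"older's inequality holds for all positive exponents. For $p<1$ we add up $p$-th powers in place of using the triangle inequality. All series that we sum are geometric, so this only affects constants.

\section{Polygons, commutators and bisection}\label{s3}

Inserting one vertex into a polygon changes its signature by terms that all contain an area.

\begin{lemma}\label{comm}
The series $e^ae^b-e^{a+b}$ has no terms of degree $0$ or $1$. Its part of degree $n\ge2$ is a linear combination, with universal coefficients, of products $u[a,b]v$, where $u,v$ are words in $a,b$ of total length $n-2$.
\end{lemma}

\begin{proof}
The series vanishes when $a$ and $b$ commute. Each homogeneous part therefore lies in the kernel of the map from the free algebra $\R\langle a,b\rangle$ onto $\R[a,b]$. This kernel is the two-sided ideal generated by $[a,b]$.
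\end{proof}

Next we need a substitute for dyadic subdivision. Let $P$ be a finite set and $\cQ$ a family with endpoints in $P$. Put $\cQ_0=\cQ$. Given $\cQ_m$, take each member that has points of $P$ in its interior, and cut it at such a point nearest to its midpoint. The two pieces are \emph{siblings}, and $\cQ_{m+1}$ is the family of all the pieces. The procedure terminates. The intervals that are never cut are exactly the intervals of $P$ that lie in members of $\cQ$. We call $(\cQ_m)$ the \emph{bisection of $\cQ$ along $P$}.

If an interval $I$ of $P$ lies in a member $J$ of $\cQ_m$, $m\ge1$, let $K_m(I)$ be the sibling of $J$. Otherwise $K_m(I)$ is undefined.

\begin{lemma}\label{bisect}
\begin{enumerate}
\item $|\cQ_m|\le2^{1-m/2}|\cQ|$.
\item Let $I=[s,t]$ be an interval of $P$ inside $[a,b]\in\cQ$. The intervals $K_m(I)$ that lie to the left of $I$ tile $[a,s]$, in the order of increasing $m$. Those that lie to the right tile $[t,b]$, in the order of decreasing $m$.
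\item The map $K_m$ is nondecreasing on the set of $I$ for which $K_m(I)$ lies to the left of $I$, and likewise for the right.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (2) and (3) are immediate from the construction. For (1), we claim that a member of $\cQ_{m+2}$ which is cut again is at most half as long as the member $[s,t]$ of $\cQ_m$ that contains it.

Let $c$ be the midpoint of $[s,t]$ and $u$ its cut point. By symmetry we may assume $u\le c$. Then $[s,u]$ is short enough, and $(u,c)$ contains no point of $P$. If $[u,t]$ is cut at $v$, then $v\ge c$, so $[v,t]$ is short enough. If $[u,v]$ is cut again, there is a point $w\in P$ with $c\le w<v$ and $w>u$. Since $v$ is at least as close to $(u+t)/2$ as $w$ is, we have $v+w\le u+t$. Hence $v-u\le t-c$, and the claim follows.

Every member of $\cQ_m$, $m\ge1$, lies in a member of $\cQ_{m-1}$ that is cut. Therefore $|\cQ_m|\le2^{-\lfloor(m-1)/2\rfloor}|\cQ|$, which gives (1).
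\end{proof}

\section{Independent copies and square functions}\label{s4}

For finitely many real random variables $B_c$ and $r\ge2$,
\begin{equation}\label{signs}
\Big\|\Big(\sum_cB_c^2\Big)^{1/2}\Big\|_{L^r}\le\max_{\epsilon_c=\pm1}\Big\|\sum_c\epsilon_cB_c\Big\|_{L^r}.
\end{equation}
Indeed, $\sum B_c^2$ is the average of $(\sum\epsilon_cB_c)^2$ over all signs, and Jensen's inequality applies.

Let $r$ be a positive even integer. For a finite-dimensional random vector $U=(U_e)$ in $L^r$, with an independent copy $\tilde U$, define
\[
\q_r(U)=\big\|\langle U,\tilde U\rangle\big\|_{L^r}^{1/2},\qquad \langle U,\tilde U\rangle=\sum_eU_e\tilde U_e .
\]

\begin{lemma}\label{semi}
If $U$ and $V$ are independent, then $\|\langle U,V\rangle\|_{L^r}\le\q_r(U)\q_r(V)$. Moreover, $\q_r$ is a continuous seminorm on $L^r$. It is unchanged by deterministic changes of sign of the coordinates, and it does not increase when coordinates are deleted.
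\end{lemma}

\begin{proof}
By independence, $E\langle U,V\rangle^r=\langle EU^{\otimes r},EV^{\otimes r}\rangle$. In particular $|EU^{\otimes r}|=\q_r(U)^r$, and the first claim is the Cauchy--Schwarz inequality. For arbitrary $U,V$, expand $\langle U+V,\tilde U+\tilde V\rangle$ and apply the first claim to the four terms. This gives the triangle inequality. Continuity follows from $\q_r(U)\le\|\,|U|\,\|_{L^r}$. Invariance under signs is clear. Deleting coordinates amounts to averaging two choices of signs.
\end{proof}

The next lemma shows that $\q_r$ behaves well under products. It assumes nothing about the joint law of the factors.

\begin{lemma}\label{prod}
Let $a=(a_c)$ and $U=(U_e)$ be random vectors, and let $e\mapsto c(e)$ be any map between their index sets. Put $W_e=a_{c(e)}U_e$.
\begin{enumerate}
\item $\q_r(W)\le\q_{2r}(a)\,\q_{2r}(U)$.
\item If $|a|_{\ell^4}\le b$ a.s.\ for a constant $b$, then $\q_r(W)\le b\,\q_r(U)$.
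\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\tilde a,\tilde U)$ be an independent copy of $(a,U)$, and put $B_c=\sum_{e:\,c(e)=c}U_e\tilde U_e$. Then
\[
|\langle W,\tilde W\rangle|=\Big|\sum_ca_c\tilde a_cB_c\Big|\le\Big(\sum_ca_c^2\tilde a_c^2\Big)^{1/2}\Big(\sum_cB_c^2\Big)^{1/2}.
\]
By \eqref{signs} and Lemma \ref{semi}, for every even $p$ the two factors have $L^p$ norms at most $\q_p(a)^2$ and $\q_p(U)^2$. H\"older's inequality with $p=2r$ gives (1). In case (2) the first factor is at most $b^2$.
\end{proof}

\begin{proposition}\label{decoupled}
Let $\xi$ and $\zeta$ be independent vector-valued processes on $T$. Suppose that all coordinates $x$ of $\xi$ and $\zeta$ satisfy {\rm(a)}, or that all satisfy {\rm(b)}, for all families $\cI$:
\begin{enumerate}
\item[(a)] $\q_r(x_\cI)\le C_r|\cI|^{\theta/2}$ for all even $r$;
\item[(b)] $\q_2(x_\cI)\le C|\cI|^{\theta/2}$, and $|x_\cI|_{\ell^4}\le C|\cI|^\beta$ a.s.
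\end{enumerate}
Let $\cI$ be a split family, let $K_j\colon\cI\to\cK_j$ be maps into families, and let $x^1,\dots,x^k$ be coordinates of $\xi$ or $\zeta$. Then
\[
\Big\|\sum_{I\in\cI}x^1_{K_1(I)}\cdots x^k_{K_k(I)}\;\xi^a_{I^-}\zeta^b_{I^+}\Big\|_{L^r}\le C_{k,r}\,|\cI|^\theta\prod_{j=1}^k|\cK_j|^\beta .
\]
In case {\rm(a)} this holds for all $r$, with $\beta=\theta/2$. In case {\rm(b)} it holds for $r=2$.
\end{proposition}

\begin{proof}
The sum is $\langle U,V\rangle$, where $U_I$ collects the factors that come from $\xi$ and $V_I$ those from $\zeta$. By Lemma \ref{semi}, its norm is at most $\q_r(U)\q_r(V)$. Remove the factors $x^j_{K_j(I)}$ one at a time by Lemma \ref{prod}, applied with $a=x^j_{\cK_j}$. Each removal yields a factor $C|\cK_j|^\beta$. The two remaining vectors $(\xi^a_{I^-})$ and $(\zeta^b_{I^+})$ each yield $C|\cI|^{\theta/2}$.
\end{proof}

Bounds of this type pass to our approximations. In the next lemma, $\mathsf n$ stands for $\q_r$, or for the $\ell^4$ or $\ell^\infty$ norm applied to a fixed path.

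\begin{lemma}\label{inherit}
Let $x$ be real-valued on $[0,1]$, with $\mathsf n(x_\cI)\le M|\cI|^\kappa$ for all families. Let $z=\int x\circ\tau\,\nu(d\tau)\in\cC_L(x)$.
\begin{enumerate}
\item $\mathsf n(z_\cI)\le L^\kappa M|\cI|^\kappa$ for all families.
\item Suppose that the maps $\tau$ move no point by more than $h$. Let $G$ be a uniform grid with spacing at least $h/4$. Let $w$ equal $z$ on a fixed subset of $G$ and $x$ on the rest of $G$. Then $\mathsf n(w_\cI)\le C_\kappa M|\cI|^\kappa$ for all families with endpoints in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each $\tau$, the nondegenerate intervals $\tau(I)$ form a family of size at most $L|\cI|$. Integrate over $\tau$.

(2) Fix $\tau$, and let $t$ run over every eighth point of $G$. The nondegenerate intervals between $t$ and $\tau(t)$ form a family of size at most $h$. Summing over the eight residue classes and integrating over $\tau$, we get $\mathsf n((w_t-x_t)_{t\in G})\le8Mh^\kappa$. The left endpoints of the members of $\cI$ are distinct, and so are the right endpoints. Hence $\mathsf n(w_\cI)\le\mathsf n(x_\cI)+16Mh^\kappa$. Finally, $h\le4|\cI|$.
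\end{proof}

\section{The main estimates}\label{s5}

In this section $X$ is an arbitrary $\R^d$-valued process on $T$. Let $r\ge2$ and $\theta,\beta>0$.

\begin{definition}
The process satisfies $\mathrm A(r,\theta,\beta)$ if for each $k\ge0$ there is $C_k$ such that
\begin{equation}\label{A}
\Big\|\sum_{I\in\cI}X_{K_1(I)}\otimes\dots\otimes X_{K_k(I)}\otimes A_I\Big\|_{L^r}\le C_k\,|\cI|^\theta\prod_{j=1}^k|\cK_j|^\beta
\end{equation}
for all split families $\cI$, all families $\cK_j$ and all nondecreasing maps $K_j\colon\cI\to\cK_j$.
\end{definition}

The condition involves a single sum, and the exponent $\beta$ may be arbitrarily small. It is preserved when $\beta$ is decreased, so we always assume $2\beta\le\theta$. Constants in this section depend only on $d$, the exponents, the level and the constants in the hypotheses. In particular they do not depend on $T$.

\subsection{From the second level to all levels}

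\begin{proposition}\label{key}
Assume $\mathrm A(r,\theta,\beta)$. Let $D\subset D'$ be finite subsets of $T$, and let $\cQ$ be a family with endpoints in $D$. Suppose that the intervals of $D$ that lie in members of $\cQ$ have length at most $h$. Then, for every $n\ge2$,
\begin{equation}\label{keyest}
\Big\|\Big(\sum_{Q\in\cQ}\big|\pi_n\big(S^{D'}_Q-S^D_Q\big)\big|^2\Big)^{1/2}\Big\|_{L^{2r/n}}\le C_n\,h^\theta\,|\cQ|^{(n-2)\beta}.
\end{equation}
\end{proposition}

\begin{proof}
First we record a special case. Let $\cK$ be a family with endpoints in a finite set $P$. Take $\cQ=\cK$ and $D'=P$, and let $D$ be the set of endpoints of $\cK$. Then \eqref{keyest} becomes
\begin{equation}\label{Fest}
\Big\|\Big(\sum_{K\in\cK}|\pi_nF^P_K|^2\Big)^{1/2}\Big\|_{L^{2r/n}}\le C_n|\cK|^{\theta+(n-2)\beta}\le C_n|\cK|^{n\beta}.
\end{equation}
We prove \eqref{keyest} by induction on $n$. The proof for level $n$ uses \eqref{Fest} only for the levels $2,\dots,n-2$, so no separate base case is needed.

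\emph{Step 1: reduction to a single refinement.} Bisect, along $D'$, the family of intervals of $D$ that lie in members of $\cQ$. Adding the cut points one generation at a time gives sets $D=P_0\subset P_1\subset\cdots$, which eventually agree with $D'$ inside $\cQ$. By Lemma \ref{bisect}, $P_{j+1}$ arises from $P_j$ by splitting a family of size at most $2^{1-j/2}h$.

It is therefore enough to treat the following case. The set $P'$ arises from $P$ by splitting a family $\cI$ of intervals of $P$, each inside a member of $\cQ$. We must prove \eqref{keyest} for $(P,P')$ with $|\cI|$ in place of $h$.

\emph{Step 2: expansion.} Let $Q=[a,b]\in\cQ$. Replacing the factors of $S^P_Q$ one by one, from left to right, gives
\begin{equation}\label{tele}
S^{P'}_Q-S^P_Q=\sum_{I=[s,t]\in\cI,\ I\subset Q}S^{P'}_{a,s}\,\big(e^{X_{I^-}}e^{X_{I^+}}-e^{X_I}\big)\,S^P_{t,b}.
\end{equation}
Let $(\cQ_m)$ be the bisection of $\cQ$ along $P$, with its sibling maps $K_m$. By Chen's identity and Lemma \ref{bisect}(2), $S^{P'}_{a,s}$ is the ordered product of the series $e^{X_K}+F^{P'}_K$ over those $K=K_m(I)$ that lie to the left of $I$. Likewise, $S^P_{t,b}$ is the ordered product of $e^{X_K}+F^P_K$ over those that lie to the right.

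Insert these products into \eqref{tele}, apply Lemma \ref{comm} to the middle factor, and take a coordinate of level $n$. In each resulting term, at most $n-2$ generations $m$ contribute a positive level. We call these generations \emph{selected}. For each selection we obtain a bounded number of terms, with bounded coefficients, of the form
\begin{equation}\label{term}
\Gamma_Q=\sum_{I\in\cI_*,\ I\subset Q}f_1(K_{m_1}(I))\cdots f_l(K_{m_l}(I))\,B_I .
\end{equation}
The ingredients do not depend on $Q$, and are as follows.
\begin{itemize}
\item $\cI_*$ consists of those $I\in\cI$ for which, for each selected $m$, the interval $K_m(I)$ exists and lies on a prescribed side of $I$.
\item $l\ge0$, and $m_1\ge\dots\ge m_l$ are selected generations. Each $f_i(K)$ is a coordinate of $\pi_{n_i}F^P_K$ or of $\pi_{n_i}F^{P'}_K$, where $2\le n_i\le n-2$.
\item $B_I$ is the product of an entry of $A_I$ and of $k=n-2-\sum n_i$ coordinates of increments of $X$. Each increment is taken over $I^-$, over $I^+$, or over $K_m(I)$ for a selected $m$.
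\end{itemize}

\emph{Step 3: estimate of one term.} By Lemma \ref{bisect}(3), condition \eqref{A} applies to the sum of the $B_I$ over any subfamily of $\cI_*$. The target families $\cK_j$ are $\{I^-\}$, $\{I^+\}$ or $\cQ_m$. Let $\mathsf b=C_k|\cI|^\theta\prod_j|\cK_j|^\beta$ be the resulting bound. A signed sum is the difference of two sums over subfamilies. So \eqref{signs} shows that, for any division of $\cI_*$ into classes $c$,
\begin{equation}\label{classes}
\Big\|\Big(\sum_c\Big|\sum_{I\in c}B_I\Big|^2\Big)^{1/2}\Big\|_{L^r}\le2\mathsf b .
\end{equation}

If $l=0$, use one class for each $Q$. Then \eqref{classes} bounds $(\sum_Q\Gamma_Q^2)^{1/2}$ in $L^r$.

If $l\ge1$, group the intervals $I$ according to the member $J$ of $\cQ_{m_1}$ that contains them. Since $m_1$ is the largest of the $m_i$, every $K_{m_i}(I)$ depends only on $J$. Moreover, $K_{m_1}(I)$ is the sibling of $J$, and distinct $J$ have distinct siblings. Put
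\[
\sigma_i=\Big(\sum_{K\in\cQ_{m_i}}f_i(K)^2\Big)^{1/2}.
\]
Bound $|f_i|$ by $\sigma_i$ for $i\ge2$, and apply the Cauchy--Schwarz inequality to the sum over $J$. For every path,
\[
\Big(\sum_Q\Gamma_Q^2\Big)^{1/2}\le\sum_Q|\Gamma_Q|\le\sigma_1\cdots\sigma_l\Big(\sum_{J\in\cQ_{m_1}}\Big|\sum_{I\in\cI_*,\ I\subset J}B_I\Big|^2\Big)^{1/2}.
\]
By \eqref{Fest}, $\|\sigma_i\|_{L^{2r/n_i}}\le C|\cQ_{m_i}|^{n_i\beta}$. The last factor is bounded in $L^r$ by \eqref{classes}. Since $\sum n_i/(2r)+1/r\le n/(2r)$, H\"older's inequality applies.

In both cases, using Lemma \ref{bisect}(1) and $|\cI|\le|\cQ|$, we obtain
\[
\Big\|\Big(\sum_Q\Gamma_Q^2\Big)^{1/2}\Big\|_{L^{2r/n}}\le C\,\mathsf b\prod_{i=1}^l|\cQ_{m_i}|^{n_i\beta}
\le C\,|\cI|^\theta|\cQ|^{(n-2)\beta}\prod_{m\text{ selected}}2^{-m\beta/2}.
\]
The last product is summable over all selections of at most $n-2$ generations. This completes the induction.
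\end{proof}

\subsection{Rough path distances}

\begin{theorem}\label{main}
Assume $\mathrm A(r,\theta,\beta)$, and let $|X|_{C^\alpha}\in L^{2r}$, where $\beta\le\alpha\le1$. Let $D,D'\subset T$ be partitions of $[0,1]$ with mesh at most $h$. Then, for all $n$ and $N$:
\begin{enumerate}
\item $\|\pi_n(S^D_{0,1}-S^{D'}_{0,1})\|_{L^{2r/n}}\le Ch^\theta$;
\item $\big\|\,\|S^D\|_{\beta/2,N}\big\|_{L^{2r}}\le C$;
\item for each $\eta<\min(\alpha,\theta)$ there is $\gamma=\gamma(\eta,\alpha,\beta,\theta)\in(0,\beta/2)$ such that
\[
\|\dist_{\gamma,N}(S^D,S^{D'})\|_{L^{r/c}}\le Ch^\eta,
\]
where $c$ depends only on $N$.
\end{enumerate}
If $T=[0,1]$, there is a random geometric H\"older rough path $\bX$ above $X$ such that {\rm(1)} and {\rm(3)} hold with $\bX$ in place of $S^{D'}$.
\end{theorem}

\begin{proof}
Comparing both partitions with $D\cup D'$, we may assume $D\subset D'$. Part (1) is Proposition \ref{key} with $\cQ=\{[0,1]\}$.

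Put $\kappa=\min(\alpha,\theta)$, and let $|g|=\sum_{n\le N}|\pi_ng|$; this norm is submultiplicative. Write $\xi\preceq a$ if $\|\xi\|_{L^{r/c}}\le Ca$ for some $c$ that depends only on $N$. Such bounds can be added and multiplied.

Let $P\subset T$ be a partition, and let $\cJ$ be a family with arbitrary endpoints in $[0,1]$. For $J\in\cJ$ let $Q$ be the convex hull of $J\cap P$. Then
\[
S^P_J=e^{u}\big(e^{v}+F^P_Q\big)e^{w},\qquad |u|,|v|,|w|\le|X|_{C^\alpha}|J|^\alpha,
\]
where $F^P_Q=0$ if $J\cap P$ has fewer than two points. The nondegenerate $Q$ form a family. So \eqref{Fest} gives
\begin{equation}\label{small}
\Big\|\max_{J\in\cJ}\|S^P_J\|_{(N)}\Big\|_{L^{2r}}\le C|\cJ|^\beta,\qquad
\max_{J\in\cJ}|S^P_J-1|\preceq|\cJ|^\kappa .
\end{equation}

Let $\cJ_m$ be the family of dyadic intervals of length $2^{-m}$. An interval $[s,t]$ with dyadic endpoints can be tiled using at most two members of each $\cJ_m$ with $2^{-m}\le t-s$. By subadditivity and continuity,
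\[
\|S^D\|_{\beta/2,N}\le2\sum_{m\ge0}2^{m\beta/2}\max_{J\in\cJ_m}\|S^D_J\|_{(N)} .
\]
With \eqref{small}, this proves (2).

For (3), put $\Lambda=1+\|S^D\|_{\beta/2,N}+\|S^{D'}\|_{\beta/2,N}$. Then $\Lambda\preceq1$. If $J_1,\dots,J_l$ tile $[s,t]$, telescoping gives
\begin{equation}\label{tele2}
|S^D_{s,t}-S^{D'}_{s,t}|\le C\Lambda^{2N}\sum_i|S^D_{J_i}-S^{D'}_{J_i}| .
\end{equation}
Let $\delta_m=\max_{J\in\cJ_m}|S^D_J-S^{D'}_J|$. By \eqref{small}, $\delta_m\preceq2^{-m\kappa}$. On the other hand, each $J\in\cJ_m$ is tiled by the convex hull of $J\cap D$ and at most two end pieces of length at most $h$. Apply Proposition \ref{key} to the hulls and \eqref{small} to the end pieces. By \eqref{tele2}, this gives $\delta_m\preceq h^\kappa$.

Fix $\varepsilon\in(0,1)$. The two bounds together give $\delta_m\preceq h^{(1-\varepsilon)\kappa}2^{-m\varepsilon\kappa}$. Using the dyadic tilings in \eqref{tele2}, we get
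\[
\Theta:=\sup_{s<t}|S^D_{s,t}-S^{D'}_{s,t}|\le C\Lambda^{2N}\sum_m\delta_m\preceq h^{(1-\varepsilon)\kappa}.
\]
For $n\le N$ we have
\[
|\pi_n(S^D_{s,t}-S^{D'}_{s,t})|\le\Theta^{1-\varepsilon}\big(2\Lambda^n(t-s)^{n\beta/2}\big)^\varepsilon .
\]
Thus $\dist_{\gamma,N}(S^D,S^{D'})\preceq h^{(1-\varepsilon)^2\kappa}$ with $\gamma=\varepsilon\beta/2$. Taking $\varepsilon$ small proves (3).

If $T=[0,1]$, part (3) shows that the signatures of the dyadic polygons are a.s.\ Cauchy in $\dist_{\gamma,N}$ for every $N$. Let $\bX$ be their limit. The estimates pass to it by Fatou's lemma.
\end{proof}

\section{Main results}\label{s6}

\subsection{Independent components}

\begin{proof}[Proof of Theorem \ref{thm1}]
Every family $\cI$ can be completed to a partition of mesh $|\cI|$. By Lemma \ref{semi}, \eqref{cross} therefore gives
\begin{equation}\label{qbound}
\q_r(X^i_\cI)\le C_r|\cI|^{\theta/2}\qquad\text{for all even }r .
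\end{equation}
For a single interval this reads $\|X^i_I\|_{L^r}\le C_r|I|^{\theta/2}$. Kolmogorov's criterion gives the claim on the H\"older seminorm.

The diagonal entries of $A_I$ vanish. The other entries are differences of products $X^a_{I^-}X^b_{I^+}$ with $a\ne b$. Apply Proposition \ref{decoupled}(a) with $\zeta=X^b$ and with $\xi$ made of the other components. It shows that $X$ satisfies $\mathrm A(r,\theta,\beta)$ for all $r$, with $\beta=\min(\alpha,\theta/2)$. Theorem \ref{main} now yields $\bX$, together with \eqref{rate1} and \eqref{rate2} along polygons.

Let $Y=Z^D$ be a general $h$-approximation. Put $n=\lceil1/h\rceil$ and $G=\{j/(2n):0\le j\le2n\}$. The spacing of $G$ lies in $[h/4,h/2]$. Let $G_0$ consist of the points with $j$ even. Let $G_1$ consist of the points with $j$ odd, together with $0$ and $1$. Define a process $W$ on $G$ by $W=X$ on $G_0$ and $W=Z$ on $G_1$. This is consistent, because $Z=X$ at $0$ and $1$.

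Both $Z$ and $W$ have independent components. By Lemma \ref{inherit} with $\mathsf n=\q_r$, they satisfy \eqref{qbound} with uniform constants. By the same lemma with the $\ell^\infty$ norm, their $\alpha$-H\"older seminorms are at most $C|X|_{C^\alpha}$. So Theorem \ref{main} applies to them as well. It bounds each step of the chain
\[
S(Z^D)\ \longrightarrow\ S(Z^{G_1})=S(W^{G_1})\ \longrightarrow\ S(W^{G_0})=S(X^{G_0})\ \longrightarrow\ \bX ,
\]
since all these partitions have mesh at most $h$. This proves \eqref{rate1} and \eqref{rate2}.

For the converse, fix a partition $D$, and let $\hat D$ be $D$ with its midpoints added. On each $I\in D$, let $\tau_+$ run through $I$ at speed $2$ and then wait. Let $\tau_-$ wait first and then run. Use $(\tau_+,\tau_-)$ for the first two coordinates, the identity for the others, and interpolate on $\hat D$. This gives a $|D|$-approximation $Y$. Exchanging $\tau_+$ and $\tau_-$ gives another one, $\bar Y$. Then
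\begin{equation}\label{leadlag}
\int_0^1Y^1\,dY^2-\int_0^1\bar Y^1\,d\bar Y^2=\sum_{[s,t]\in D}X^1_tX^2_{s,t}-\sum_{[s,t]\in D}X^1_sX^2_{s,t}=\sum_{I\in D}X^1_IX^2_I .
\end{equation}
The left side is $O(|D|^\theta)$ in all moments. The right side has the law of the sum in \eqref{cross}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\Omega^i_M$ be the event that the $\alpha$-H\"older seminorm and the $p$-variation norm of $X^i$ are both at most $M$. Put $\hat X^i=X^i1_{\Omega^i_M}$. These processes are independent. By \eqref{cov} and Lemma \ref{semi}, and by the definition of $\Omega_M^i$,
\[
\q_2(\hat X^i_\cI)\le\q_2(X^i_\cI)\le C|\cI|^{\theta/2},\qquad
|\hat X^i_\cI|_{\ell^4}^4\le M^p\,(M|\cI|^\alpha)^{4-p}.
\]
By Proposition \ref{decoupled}(b), $\hat X$ satisfies $\mathrm A(2,\theta,\beta)$ with $\beta=\min(\theta/2,\alpha(1-p/4))$. By Lemma \ref{inherit}, so do the processes $Z$ and $W$ built from $\hat X$ as in the preceding proof. That proof gives \eqref{rate1} and \eqref{rate2} for $\hat X$, in $L^s$ for some $s>0$ that depends on the level. The exponent $\gamma$ does not depend on $M$.

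On $\bigcap_i\Omega^i_M$ we have $\hat X=X$. The limits for different $M$ are therefore consistent and define $\bX$. The probability of this event tends to $1$ as $M\to\infty$, which gives tightness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corWZ}]
Take $\gamma$ from \eqref{rate2} and $N=\lfloor1/\gamma\rfloor$. By \eqref{rate2} the norms $\|S(Y)\|_{\gamma,N}$ are tight, so (L) gives the first claim. For the second, use \eqref{rate2} with an exponent slightly larger than $\eta$ and a high moment. By the Borel--Cantelli lemma, $\dist_{\gamma,N}(S(Y_k),\bX)=O(k^{-\eta})$ a.s. Now apply (L) path by path.
\end{proof}

\begin{remark}\label{scaling}
Scaling gives the expected regularity of $\bX$. Suppose that the processes $(\ell^{-H}X_{s,s+\ell u})_{u\in[0,1]}$ satisfy \eqref{cross}, uniformly in $s$ and $\ell$. Then \eqref{rate1} for the trivial partition gives $\|\pi_n\bX_{s,t}\|_{L^r}\le C(t-s)^{nH}$. By Kolmogorov's criterion, $\bX$ is H\"older of every order below $H$.
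\end{remark}

\subsection{The covariance condition}

\begin{proposition}\label{rho}
Let $X$ be a real, square integrable process.
\begin{enumerate}
\item If $R$ has finite $\rho$-variation with $\rho<2$, and $\|X_I\|_{L^2}\le C|I|^a$, then \eqref{cov} holds with $\theta=a(2-\rho)$.
\item If \eqref{cov} holds, then $\|X_I\|_{L^2}\le C|I|^{\theta/2}$, and $R$ has finite $\rho$-variation whenever $2/(1+\theta)<\rho<2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), note that $R(I\times J)^2\le C|D|^{2a(2-\rho)}|R(I\times J)|^\rho$ for $I,J\in D$.

In (2), the first bound is a single term of \eqref{cov}. Given partitions $D,D'$, let $\cI_m$ consist of the intervals of $D$ with length in $(2^{-m-1},2^{-m}]$. Define $\cI'_n$ in the same way from $D'$. Then
\[
\sum_{I\in\cI_m,\,J\in\cI'_n}R(I\times J)^2=E\Big[\sum_{I\in\cI_m}X_I\tilde X_I\sum_{J\in\cI'_n}X_J\tilde X_J\Big]\le\q_2(X_{\cI_m})^2\q_2(X_{\cI'_n})^2\le C2^{-(m+n)\theta}.
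\]
The sum has at most $2^{m+n+2}$ terms. By H\"older's inequality, the corresponding sum of $\rho$-th powers is at most $C2^{(m+n)(1-\rho(1+\theta)/2)}$. This is summable in $m$ and $n$.
\end{proof}

If $X$ is Gaussian, or lies in a finite sum of Wiener chaoses, then all $L^r$ norms of $\sum X^i_I\tilde X^i_I$ are equivalent \cite[Theorem 5.10]{J97}. So \eqref{cross} and \eqref{cov} coincide. Taking $a=1/(2\rho)$ gives $\theta=1/\rho-1/2\le a$, and Corollary \ref{corWZ} returns the Wong--Zakai rate of \cite{FR14}.

\begin{proof}[Proof of Corollary \ref{corG}]
An a.s.\ finite H\"older seminorm of a Gaussian process has all moments, by Fernique's theorem. So Theorem \ref{thm1} and Corollary \ref{corWZ} give $\eta_*\ge\min(\alpha_*,\theta_*)$.

Now let $0<\eta<\eta_*$. Consider the system $dy^1=dx^1$, $dy^2=\phi(y^1)\,dx^2$, started at $0$, where $\phi\in C_c^\infty$ is the identity on $[-M,M]$. On the event $\{|X^1|_\infty\le M\}$ we have $y^2_1(Y)=\int Y^1dY^2$. Since $M$ is arbitrary, \eqref{leadlag} shows that the variables $|D|^{-\eta}\sum X^1_IX^2_I$ are tight. By equivalence of moments and the Paley--Zygmund inequality, they are bounded in $L^2$. Hence $\eta_*\le\theta_*$.

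We also have $\theta_*\le1$. Indeed, choose $t$ with $E(X^1_t)^2>0$, and a partition of mesh at most $1/n$ that divides $[0,t]$ into $n$ intervals. Then $(E(X_t^1)^2)^2\le n^2\sum R^1(I\times J)^2$. In particular $\eta<1$.

Let $\Delta^n$ be the difference between the dyadic polygons of $X^1$ of orders $n+1$ and $n$. The equation $dy=dx^1$ shows that the Gaussian variables $2^{n\eta}\Delta^n_t$ are tight, hence bounded in $L^2$. As $\Delta^n$ is piecewise linear, $\|\Delta^n_{s,t}\|_{L^2}\le C2^{-n\eta}\min(1,2^n(t-s))$. Summing over $n$ gives $\|X^1_{s,t}\|_{L^2}\le C(t-s)^\eta$. By Kolmogorov's criterion, $\eta\le\alpha_*$.

The last assertion of the corollary follows from Proposition \ref{rho}.
\end{proof}

\begin{example}\label{exH}
Let the components be independent, self-similar with index $H\le1/2$, with stationary increments and all moments. Up to constant factors, their second moments are those of fBm. These have finite $1/(2H)$-variation \cite{FV11}, and the paths are H\"older of every order below $H$. For $H>1/4$, Theorem \ref{thm2} applies with $\theta=2H-1/2$. The Wong--Zakai error is therefore $O(h^{2H-1/2-\varepsilon})$ in probability. For processes in a finite chaos, such as the fractionally filtered Hermite processes of \cite{BT14}, Theorem \ref{thm1} applies and the rate is almost sure. For $H\le1/4$ and nonzero components, the difference \eqref{leadlag} on the uniform grid has second moment at least $cn^{1-4H}$. So already the second level fails to converge in $L^2$.
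\end{example}

\begin{example}\label{exGK}
Let $X$ be centred and Gaussian, with independent components and $\alpha$-H\"older paths. Suppose that the Cameron--Martin space $\mathcal H^i$ of each component embeds continuously into the paths of finite $q$-variation, where $\alpha+1/q>1$. Let $q'$ be conjugate to $q$. Given $\tilde X$, the sum in \eqref{cross} is Gaussian with standard deviation
\[
\sup_{\|g\|_{\mathcal H^i}\le1}\sum_{I\in D}g_I\tilde X^i_I\le C\,|(\tilde X^i_I)_{I\in D}|_{\ell^{q'}}\le C|\tilde X|_{C^\alpha}|D|^{\alpha+1/q-1}.
\]
So $X$ lifts at rate $\theta=\alpha+1/q-1$, however small $\alpha$ is. Under the localized hypothesis of \cite{GK}, Remark \ref{scaling} also gives the H\"older regularity of the lift that is obtained there.
\end{example}

\subsection{Dependent components}

\begin{proof}[Proof of Theorem \ref{thm3}]
The bound \eqref{qbound} holds as before. For the positive statements it suffices, by Theorem \ref{main}, to verify $\mathrm A(r,\theta,\theta/2)$ for all $r$. Write $W_I=X_{K_1(I)}\otimes\dots\otimes X_{K_k(I)}$.

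(1) We have $\pi_2S^D_{0,1}=\frac12X_1^{\otimes2}+\frac12\sum_{[s,t]\in D}[X_s,X_t]$. Taking expectations shows that \eqref{mean} is necessary.

Assume \eqref{mean}. If $I=[s,t]$ is split at $u$, then $A_I=[X_s,X_u]+[X_u,X_t]-[X_s,X_t]$. Complete $\cI$ to a partition $D$ of the same mesh, and let $D'$ also contain the cut points. Then $\sum_IEA_I=m(D')-m(D)$. Apply this to the subfamilies on which a given entry of $EA_I$ has a given sign. We get $\sum_I|EA_I|\le C|\cI|^\theta$. Since $\|W_I\|_{L^r}\le C\prod_j|\cK_j|^{\theta/2}$, the sum $\sum_IW_I\otimes EA_I$ obeys the bound in \eqref{A}.

For the rest, put $\xi=(X+\tilde X)/2$ and $\zeta=(X-\tilde X)/2$. These processes are independent, each has the law of $X/\sqrt2$, and $X=\xi+\zeta$. Moreover,
\[
\sum_IW_I\otimes(A_I-EA_I)=4\,E\Big[\sum_IW_I\otimes[\xi_{I^-},\zeta_{I^+}]\ \Big|\ X\Big].
\]
Expand $W_I$ using $X=\xi+\zeta$. Then apply Jensen's inequality and Proposition \ref{decoupled}(a).

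(2) For $\delta\in\{0,1\}^{\mathbb N}$ put $\xi=\sum_k\delta_kf_k\chi_k$ and $\zeta=X-\xi$. For fixed $\delta$ these processes are independent. Each is a conditional expectation of $X$, so by Jensen's inequality its coordinates satisfy \eqref{qbound}. Average over $\delta$ with independent fair coins. Since $[\chi_k,\chi_k]=0$,
\[
A_I=4\,E_\delta\,[\xi_{I^-},\zeta_{I^+}] .
\]
This is immediate for finite series and extends by $L^r$ convergence. Conclude with Proposition \ref{decoupled}(a), as in (1).
\end{proof}

\subsection{Arbitrary processes}

\begin{proof}[Proof of Theorem \ref{thm4}]
A polynomial line integral is a linear combination of iterated integrals, with coefficients that are polynomials in the starting point. This proves one implication. For the other, fix $Z\in\cC_L(X)$ and $0<\eta<\theta$. We verify \eqref{A} for $Z$, uniformly in $Z$. From now on $A_I=[Z_{I^-},Z_{I^+}]$.

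\emph{Step 1: weights given by values of $Z$.} Let $\cI$ be a split family, and let $p_1,\dots,p_k\colon\cI\to[0,1]$ be nondecreasing. Fix indices $i\ne j$ and $c_1,\dots,c_k$. We claim that
\begin{equation}\label{tags}
\Big\|\sum_{I\in\cI}Z^{c_1}_{p_1(I)}\cdots Z^{c_k}_{p_k(I)}\,A_I^{ij}\Big\|_{L^r}\le C|\cI|^\eta .
\end{equation}

Consider the polygon in $[0,1]^{k+1}$ that starts at $(0,\dots,0)$, visits $(s,p_1(I),\dots,p_k(I))$ and $(t,p_1(I),\dots,p_k(I))$ for each $I=[s,t]$ in turn, and ends at $(1,\dots,1)$. Parametrize it by the mean of its coordinates. Its components $\tau_0,\dots,\tau_k$ are then nondecreasing and $(k+1)$-Lipschitz. Each $I$ corresponds to a parameter interval $\hat I$ with $|\hat I|\le|I|$. On $\hat I$, the map $\tau_0$ runs through $I$, while $\tau_l=p_l(I)$ for $l\ge1$. Let $D$ be a partition of mesh at most $|\cI|$ that has the $\hat I$ among its intervals. Let $D'$ also contain the points of the $\hat I$ that correspond to the cut points.

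Let $e_1,\dots,e_d$ be the standard basis. For $\mu=(\lambda,\lambda',\mu_1,\dots,\mu_k)\in[0,1]^{k+2}$ put
\[
W=\lambda\,(Z^i\circ\tau_0)\,e_i+\lambda'\,(Z^j\circ\tau_0)\,e_j+\sum_{l=1}^k\mu_l\,(Z^{c_l}\circ\tau_l)\,e_{c_l}.
\]
Let $P(z)=z^iz^{c_1}\cdots z^{c_k}$ and $\Phi=\int P(z)\,dz^j$. Up to a bounded scalar factor in each coordinate, $W$ belongs to $\cC_{k+1}(Z)\subset\cC_{(k+1)L}(X)$. Since $P$ is a monomial, these factors come out of $\Phi$. Hence
\[
\Psi(\mu)=\Phi(W^{D'})-\Phi(W^D)
\]
has $L^r$ norm at most $C|\cI|^\eta$, uniformly in $\mu$. Now $\Psi$ is a polynomial in $\mu$ of degree at most $k+2$. Its coefficients are fixed linear combinations of finitely many of its values, so they satisfy the same bound.

On $\hat I$ only the coordinates $i$ and $j$ of $W$ move. By Green's formula,
\[
\Psi(\mu)=\frac{\lambda\lambda'}2\sum_{I\in\cI}A^{ij}_I\;\overline{\partial_iP}(I),
\]
where the bar denotes the average, in barycentric coordinates, over the triangle between $W^{D'}$ and $W^D$ on $\hat I$. The polynomial $\partial_iP$ is a positive integer multiple of $z^{c_1}\cdots z^{c_k}$. On the triangle, $z=\sum_l\mu_lZ^{c_l}_{p_l(I)}e_{c_l}$ plus terms linear in $(\lambda,\lambda')$. So the coefficient of $\lambda\lambda'\mu_1\cdots\mu_k$ in $2\Psi$ is a positive integer multiple of the sum in \eqref{tags}. This proves the claim.

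\emph{Step 2: gaining the exponent $\beta$.} Let $\Sigma_m$ be the part of the sum in \eqref{A}, formed with $Z$, that comes from the intervals $I$ with length in $(2^{-m-1},2^{-m}]$. The endpoints of $K_j(I)$ are nondecreasing in $I$. So \eqref{tags} gives $\|\Sigma_m\|_{L^r}\le C2^{-m\eta}$. There are at most $2^{m+1}$ such intervals, so the H\"older bound gives $\|\Sigma_m\|_{L^r}\le C2^m\prod_j|\cK_j|^\alpha$. Therefore, for small $\varepsilon>0$,
\[
\|\Sigma_m\|_{L^r}\le C2^{-m\eta'}\prod_j|\cK_j|^{\varepsilon\alpha},\qquad\eta'=(1-\varepsilon)\eta-\varepsilon .
\]
Summing over $m$, we see that $Z$ satisfies $\mathrm A(r,\eta',\varepsilon\alpha)$ for all $r$. The exponent $\eta'$ can be taken arbitrarily close to $\theta$. Theorem \ref{main} now gives the robust convergence of all iterated integrals and, for $Z=X$, the lift.
\end{proof}

\subsection{An invariance principle and the simplified Euler scheme}

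Invariance principles in rough path topology, such as the one for random walks in \cite{BFH09}, usually require estimates of the iterated sums in the model at hand. For independent components, second moments suffice.

\begin{corollary}\label{corIP}
Let $X^{(k)}$ be processes with independent components that start at $0$ and are piecewise linear on deterministic partitions. Suppose that they satisfy \eqref{cov} with common constants, and that $|X^{(k)}|_{C^\alpha}$ is tight for some $\alpha>1/4$. If the finite-dimensional laws of $X^{(k)}$ converge to those of $X$, then $X$ satisfies the hypotheses of Theorem \ref{thm2}. Moreover, for some $\gamma>0$, $S(X^{(k)})\to\bX$ in law with respect to $\dist_{\gamma,N}$ for every $N$. In particular, $y(X^{(k)})\to y(\bX)$ in law.
\end{corollary}

\begin{proof}
Independence and H\"older continuity pass to the limit. Square integrability and \eqref{cov}, written as \eqref{cross} with $r=2$, pass to it by Fatou's lemma. The constants in the proof of Theorem \ref{thm2} depend only on $M$, the exponents and the constant in \eqref{cov}. The lift of $X^{(k)}$ is its signature. Hence
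\[
\dist_{\gamma,N}\big(S((X^{(k)})^D),S(X^{(k)})\big)\to0\qquad\text{as }|D|\to0,
\]
in probability and uniformly in $k$. Likewise $S(X^D)\to\bX$ in probability. For fixed $D$, the signature of the polygon is a continuous function of its vertices, so $S((X^{(k)})^D)\to S(X^D)$ in law. These three facts give the convergence of $S(X^{(k)})$. That of the solutions follows from (L).
\end{proof}

\begin{remark}
As in \cite{DNT12,FR14}, the rates pass to the simplified step-$n$ Euler scheme, which uses only increments of $X$. One step of this scheme is the Taylor polynomial of degree $n$ of the time-one flow of $\sum_iX^i_IV_i$. Its local error is at most $C|X_I|^{n+1}$. By (L), the flows driven by $X^D$ have Lipschitz constants controlled by $\|S^D\|_{\gamma,N}$. On the grid, the scheme therefore differs from $y(X^D)$ by $O(|D|^{(n+1)\alpha-1})$, provided this exponent is positive. So it attains the rates of Corollary \ref{corWZ} once $(n+1)\alpha-1\ge\min(\alpha,\theta)$. In Example \ref{exH} the choice $n=3$ suffices, whatever the law.
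\end{remark}

\end{document}
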